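\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{{\Large{\bf On consecutive norms}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every number field $K$ there are infinitely many positive integers $n$ such that
both $n$ and $n+1$ are norms of algebraic integers of $K$. We prove that the number of
such $n\leq X$ is $\gg X/(\log X)^k$, where $k$ depends only on $K$.
\end{abstract}

\bigskip

Let $K$ be a number field with ring of integers $\cO_K$. The analogue of the twin prime
problem for norms asks whether there are infinitely many positive integers $n$ for which
the system
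\begin{equation} \label{twin}
N_{K/\Q}(\alpha)=n, \qquad N_{K/\Q}(\beta)=n+1
\end{equation}
has a solution $\alpha,\beta\in\cO_K$. For some special fields a polynomial identity
gives the answer. For instance, if $K$ is generated by a root $\gamma$ of an irreducible
binomial, then $N_{K/\Q}(1+t\gamma)=1+N_{K/\Q}(t\gamma)$ for all $t\in\Z$. For $K=\Q(i)$
the number of $n\leq X$ in (\ref{twin}) has the order of magnitude $X/\log X$. Here the upper
bound is due to Rieger \cite{Rie}, and the lower bound to Hooley \cite{Hoo} and
Indlekofer \cite{Ind}. Nowak \cite{Now} extended the upper bound to all normal fields;
in degree $d$ it reads $O(X/(\log X)^{2-2/d})$.

The corresponding problem in rational numbers is well understood. Heath-Brown and
Skorobogatov \cite{HBS} applied the circle method to two linear polynomials represented by
an arbitrary norm form, and Browning and Matthiesen \cite{BM} treated any number of linear
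polynomials by additive combinatorics. Both methods use the denominator as an additional
variable. The known results on integral points do not cover (\ref{twin}). For products
of linear polynomials, Derenthal and Wei \cite{DW} need at least two variables. Cao, Wei and Xu
\cite{CWX} consider the equation $N_{K/\Q}(\alpha)=P(t)$, but when $P$ has rational roots they
assume Schinzel's hypothesis and take $K$ cyclic. In another direction, Thorner's theorem
\cite{Tho} on bounded gaps between primes in Chebotarev sets, made quantitative by
Maynard \cite{May}, shows that {\em some} positive integer $h$ occurs infinitely often as a
difference of two norms, without identifying $h$. As far as we know, for a general
field $K$ not even one positive integer $n$ satisfying (\ref{twin}) has been shown to exist.

We solve the problem for all number fields.

\begin{theorem} \label{tm1}
For every number field $K$ there are infinitely many positive integers $n$ such that
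$n$ and $n+1$ are both norms of totally positive elements of $\cO_K$.

More generally, there are positive integers $k$ and $M$, depending only on $K$, with the
following property. If $h\geq 1$ and $h\equiv 0,\pm 1 \pmod{M}$, then for large $X$ the
number of $n\leq X$ such that $n$ and $n+h$ are both norms of totally positive elements of
$\cO_K$ is $\gg_{K,h} X/(\log X)^k$.
\end{theorem}

It follows that every shift occurs once a fixed denominator is allowed.

\begin{corollary} \label{cor1}
For every non-zero integer $h$ the equation
$$ N_{K/\Q}(\beta)-N_{K/\Q}(\alpha)=h $$
has solutions $\alpha,\beta\in M^{-1}\cO_K$ with $N_{K/\Q}(\alpha)$ arbitrarily large.
\end{corollary}

To see this, we may assume by symmetry that $h>0$. Apply Theorem \ref{tm1} with the shift
$M^{[K:\Q]}h$, and divide both algebraic integers by $M$.

\medskip

Theorem \ref{tm1} will be deduced from a statement about ideals. Let $E$ be a Galois
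extension of $\Q$ of degree $d\geq 2$, and let $\Delta$ be the absolute value of its
discriminant. Let $\cN$ be the set of norms of non-zero integral ideals of $E$, and $\cP$ the
set of primes which split completely in $E$. For a prime $p$, let $f_p$ be its residue degree
in $E$, and let $N_p\subset\Q_p^*$ be the group of norms from a completion of $E$ above $p$.
This is also the group of norms from $(E\otimes\Q_p)^*$. It is open, it contains all $d$-th
powers, and $v_p(N_p)=f_p\Z$. If $p\nmid\Delta$, then $N_p$ consists of all $z\in\Q_p^*$ with
$f_p\mid v_p(z)$. A positive integer $n$ lies in $\cN$ if and only if $f_p\mid v_p(n)$ for all
$p$. We use the convention $v_p(0)=\infty$.

\begin{theorem} \label{tm2}
There are positive integers $k$ and $M$, depending only on $E$, with the following property.
Let $h$ be a positive integer such that for each prime $p\mid M$ at least one of the conditions
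\begin{equation} \label{loc}
h\in N_p, \qquad -h\in N_p, \qquad v_p(h)\geq v_p(M)
\end{equation}
holds. Then for large $X$ we have
$$ \#\{n\leq X \,:\, n\in\cN,\ n+h\in\cN\} \gg_{E,h} \frac{X}{(\log X)^k}. $$
Moreover, the hypothesis holds whenever $h\equiv 0,\pm 1\pmod{M}$.
\end{theorem}

Given $K$, let $H$ be its narrow Hilbert class field, and choose $E\supset H$. Suppose that
$n$ is the norm of an integral ideal $\mathfrak{A}$ of $E$. The ideal $N_{E/K}(\mathfrak{A})$
is the norm of an ideal of $H$, so its Artin symbol in $H/K$ is trivial. It therefore has a
totally positive generator $\alpha\in\cO_K$, and $n=N_{K/\Q}(\alpha)$. Hence
Theorem \ref{tm2} implies Theorem \ref{tm1}.

\medskip

A small example shows what we are going to construct. Let $E=\Q(\cos\frac{2\pi}{7})$. Then
$\cP$ consists of the primes $\equiv\pm1\pmod 7$, and $7,8\in\cN$. The linear polynomials
$$ L_1=686m+503, \quad L_2=896m+657, \quad L_3=784m+575 $$
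take only values $\equiv\pm1\pmod 7$, and they satisfy the identities
$$ 49L_2-64L_1=1, \quad 7L_3-8L_1=1, \quad 8L_3-7L_2=1, $$
in which all coefficients belong to $\cN$. So we get consecutive norms whenever two of the
three values are prime, no matter which two. For $m=11$ they are $73591=7\cdot 10513$ and
$73592=8\cdot 9199$.

Systems of linear polynomials, any two of which are connected by such an identity, were
used by Heath-Brown \cite{HB} in his work on the divisor function at consecutive integers.
Goldston, Graham, Pintz and Y\i ld\i r\i m \cite{GGPY} combined systems of this kind with a
sieve for small gaps, and we follow the same plan. The difficulty is that the system must be
very large, while all the coefficients in the identities must be norms. We build such a system
one member at a time, using the theorem of Browning and Matthiesen. That theorem introduces new
primes over which we have no control, and the main point is to arrange that these primes never
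appear in denominators.

\bigskip

Besides class field theory, the proof uses the following three results.

\smallskip

(A) (Browning and Matthiesen \cite[Theorem 1.3]{BM}.) {\em Let $g_0,\ldots,g_j\in\Q[u,v]$ be
pairwise non-proportional linear forms, and let $\mathbf{N}$ be the norm form of $E$ with
respect to a basis over $\Q$. Then the variety
$$ 0\neq \mathbf{N}(\mathbf{z}_i)=g_i(u,v) \qquad (0\leq i\leq j) $$
satisfies the Hasse principle and weak approximation.}

\smallskip

(B) (M.~R.~Murty and V.~K.~Murty \cite{MM}; see also \cite{MP}.) {\em Let $F/\Q$ be a finite
Galois extension with group $G$, and let $\tau$ be a central element of $G$ which lies in an
abelian subgroup of index $d$. Let $\pi_\tau(t;q,u)$ be the number of unramified primes
$p\leq t$ with Frobenius element $\tau$ and $p\equiv u\pmod q$. If
$0<\eta<1/\max(d-2,2)$ and $A>0$, then
$$ \sum_{\substack{q\leq Y^{\eta}\\ (q,\,{\rm disc}\,F)=1}} \max_{(u,q)=1}\,\max_{t\leq Y}
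\Big|\pi_\tau(t;q,u)-\frac{\pi(t)}{|G|\,\varphi(q)}\Big| \ll_{F,\eta,A} \frac{Y}{(\log Y)^A}. $$}%
It is essential for us that the range of $\eta$ depends on the index $d$ and not on $|G|$.

\smallskip

A system of distinct polynomials $L_i(m)=a_im+b_i$, $1\leq i\leq k$, with positive integer
coefficients is {\em admissible} if no prime divides $L_1(m)\cdots L_k(m)$ for all $m\in\Z$.
Let $P_i(y;q,u)$ be the number of integers $m\equiv u\pmod q$ with $y\leq m<2y$ and
$L_i(m)\in\cP$, and put $P_i(y)=P_i(y;1,0)$.

\smallskip

(C) (Maynard \cite[Theorem 3.1]{May}, with $\mathcal{A}=\mathbb{N}$ and $\alpha=1$.) {\em For
$0<\theta<1$ there is a constant $C>0$, depending only on $\theta$, with the following property.
Fix an admissible system of $k\geq C$ polynomials, a positive integer $B$ and a number
$\delta>1/\log k$. Suppose that for each $i$ and all large integers $y$ we have
\begin{equation} \label{hyp1}
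\sum_{\substack{q\leq y^{\theta}\\ (q,B)=1}} \max_{(L_i(u),q)=1}
\Big|P_i(y;q,u)-\frac{\varphi(a_i)}{\varphi(a_iq)}P_i(y)\Big|
\leq \frac{P_i(y)}{(\log y)^{100k^2}},
\end{equation}
\begin{equation} \label{hyp2}
\frac{\varphi(B)}{B}\,\frac{\varphi(a_i)}{a_i}\,P_i(y)\geq \frac{\delta y}{\log y}.
\end{equation}
Then for large $y$ there are $\gg y/(\log y)^k$ integers $m\in[y,2y)$ for which at least
$C^{-1}\delta\log k$ of the numbers $L_i(m)$ lie in $\cP$.}

\bigskip

We begin the proof of Theorem \ref{tm2} by choosing $k$. Put
$$ \theta=\frac{1}{d+2}, \qquad B=\Delta, \qquad \delta=\frac{\varphi(\Delta)}{2d\Delta}, $$
and fix an integer $k\geq C$ with $\delta\log k>\max(1,2C)$. Thus $k$ depends only on $E$.
Let $\zeta_a$ denote a primitive $a$-th root of unity. We call a polynomial $am+b$ with
$(a,b)=1$ {\em compatible} if the automorphism $\zeta_a\mapsto\zeta_a^b$ is trivial on
$E\cap\Q(\zeta_a)$. We claim that every admissible system of $k$ compatible polynomials satisfies
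\begin{equation} \label{sieve}
\#\{m\in[y,2y) \,:\, \mbox{at least two of the $L_i(m)$ lie in $\cP$}\} \gg \frac{y}{(\log y)^k}
\end{equation}
for large $y$. This is a variant of \cite[Theorem 3.5]{May}. There the $a_i$ are assumed to be
coprime to $\Delta$, which ours will not be.

By (C), it suffices to check (\ref{hyp1}) and (\ref{hyp2}). Fix $i$ and drop it from the
notation. Write $a=a'a''$, where all prime factors of $a'$ divide $\Delta$ and $(a'',\Delta)=1$.
The field $F=E(\zeta_{a'})$ is Galois over $\Q$ and unramified outside $\Delta$. Its group $G$
embeds in ${\rm Gal}(E/\Q)\times(\Z/a'\Z)^*$, so $|G|\leq d\varphi(a')$. By compatibility, $G$
contains the element $\tau=(1,b)$. This element is central, and it lies in the abelian subgroup
${\rm Gal}(F/E)$, which has index $d$. A prime $p\nmid\Delta$ has Frobenius element $\tau$ if and
only if $p\in\cP$ and $p\equiv b\pmod{a'}$.

Let $(q,\Delta)=1$ and $(L(u),q)=1$. Then $a''q$ is coprime to $\Delta$, to $a'$ and to $L(u)$.
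Hence $P(y;q,u)$ counts the primes $p\in[L(y),L(2y))$ with Frobenius element $\tau$ and
$p\equiv L(u)\pmod{a''q}$. We apply (B) with $\eta=1/(d+1)$ and $Y=L(2y)$, noting that
$a''y^\theta\leq Y^\eta$ for large $y$. This gives
$$ P(y;q,u)=\frac{\pi(L(2y))-\pi(L(y))}{|G|\,\varphi(a''q)}+R(q,u), $$
where, for every $A>0$,
$$ \sum_{\substack{q\leq y^{\theta}\\ (q,\Delta)=1}} \max_{(L(u),q)=1}|R(q,u)|
\ll \frac{y}{(\log y)^A}. $$
The case $q=1$ and the prime number theorem yield
$$ P(y)\geq (1+o(1))\,\frac{ay}{d\,\varphi(a)\log y}, $$
which implies (\ref{hyp2}). Since
$\varphi(a'')/\varphi(a''q)=\varphi(a)/\varphi(aq)\leq 1/\varphi(q)$, the main terms cancel on
the left hand side of (\ref{hyp1}), which is therefore $O(y/(\log y)^{A-1})$. Taking
$A=100k^2+3$, we get (\ref{hyp1}) for large $y$. This proves (\ref{sieve}).

\bigskip

Next we solve the local version of the construction problem. Given $h$, we call a tuple
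$(r_1,\ldots,r_k;\xi)\in\Q_p^{k+1}$ {\em good at $p$} if
\begin{eqnarray}
r_j-r_i\in N_p & & \mbox{for all } i<j, \label{g1} \\
h(\xi+r_i)\in N_p & & \mbox{for all } i, \label{g2} \\
v_p(h(\xi+r_i))\geq v_p(r_j-r_i) & & \mbox{for all } i\neq j. \label{g3}
\end{eqnarray}
The good tuples form an open subset of $\Q_p^{k+1}$.

Let $S$ be the set of primes $p$ such that $p\leq k$ or $p\mid\Delta$. For $p\in S$ choose a
positive multiple $e_p$ of $d$ with $1+p^{e_p}\Z_p\subset N_p$, and put
$$ M=\prod_{p\in S}p^{ke_p}. $$
Then (\ref{loc}) holds at all $p\mid M$ when $h\equiv 0,\pm1\pmod M$, which is the last
assertion of Theorem \ref{tm2}.

From now on $h$ is fixed and satisfies the hypothesis of Theorem \ref{tm2}. Let $T$ consist
of $S$ and the prime factors of $h$. We show that there is a good tuple at each $p\in T$.
First let $p\in S$, and write $e=e_p$ and $w=p^e$. Then $w\in N_p$, and $1-w^l\in N_p$ for
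all $l\geq1$.

If $h\in N_p$, we take $r_i=w^{-i}$ and $\xi=0$. For $i<j$ we have
$r_j-r_i=w^{-j}(1-w^{j-i})$, and both $r_i$ and $r_j$ have valuation at least $-ej$. So
(\ref{g1})--(\ref{g3}) hold.

If $-h\in N_p$, we take $r_i=-w^i$ and $\xi=0$. For $i<j$ we have $r_j-r_i=w^i(1-w^{j-i})$,
and both $r_i$ and $r_j$ have valuation at least $ei$. Again (\ref{g1})--(\ref{g3}) hold.

If $v_p(h)\geq ke$, we take $r_i=-w^i$ and $\xi=w^s/h$, where $s=\lfloor v_p(h)/e\rfloor\geq k$.
Then $v_p(\xi)\leq 0$, so $h(\xi+r_i)=w^s(1+r_i/\xi)\in w^s(1+p^e\Z_p)$. This number lies in
$N_p$, and its valuation $es$ exceeds that of every difference $r_j-r_i$.

Finally, if $p\in T\setminus S$, we take $r_i=i$ and $\xi=1/h$. Since $p>k$ and $p\mid h$,
the numbers $j-i$ and $h(\xi+r_i)=1+hi$ are $p$-adic units. They lie in $N_p$ because
$p\nmid\Delta$.

For each $p\in T$ we now fix a good tuple $(\rho_{1,p},\ldots,\rho_{k,p};\xi_p)$. We also fix
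open neighbourhoods $U_{i,p}$ of $\rho_{i,p}$ such that $(r_1,\ldots,r_k;\xi_p)$ is good
whenever $r_i\in U_{i,p}$ for all $i$.

\bigskip

We come to the main step, the passage from these local tuples to a global one. Say that
distinct rational numbers $r_1,\ldots,r_j$ {\em have a centre at $p$} if there is an index
$c\leq j$ such that
\begin{equation} \label{centre}
v_p(r_i-r_c)\geq v_p(r_i-r_l) \qquad \mbox{for all } i\neq l.
\end{equation}
In other words, $r_c$ is a nearest $p$-adic neighbour of each of the other numbers. By
induction on $j\leq k$ we construct rational numbers $r_1<\cdots<r_j$ such that
\begin{itemize}
\item[(i)] $r_l-r_i\in N_{E/\Q}(E^*)$ for $i<l\leq j$;
\item[(ii)] $r_i\in U_{i,p}$ for $i\leq j$ and $p\in T$;
\item[(iii)] $r_1,\ldots,r_j$ have a centre at every prime $p\notin T$.
\end{itemize}
For $j=1$ only (ii) is a restriction, and it can be met by weak approximation in $\Q$.

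Suppose that $r_1,\ldots,r_j$ have been found, with $j<k$. Let $W$ be the finite set of
primes $p\notin T$ for which some $r_i$ is not in $\Z_p$ or some difference $r_l-r_i$, $i<l$,
is not in $\Z_p^*$. Consider the variety
$$ V: \qquad 0\neq\mathbf{N}(\mathbf{z}_0)=v, \qquad
0\neq\mathbf{N}(\mathbf{z}_i)=u-r_iv \quad (1\leq i\leq j). $$
Over every completion of $\Q$ it has a point with $v=1$. Over $\mathbb{R}$ we take $u=r_j+1$,
so that all $u-r_i$ are positive. For $p\in T$ we take $u=\rho_{j+1,p}$, so that
$u-r_i\in N_p$ by (ii) and the choice of the sets $U_{i,p}$. For $p\notin T$ we take
$u=p^{-ds}$, with $s$ so large that $-ds<v_p(r_i)$ and $u-r_i=p^{-ds}(1-p^{ds}r_i)$ is a
$d$-th power for all $i\leq j$.

By (A), $V$ has a rational point arbitrarily close to these local points at the real place
and at the primes in $T\cup W$. Put $r_{j+1}=u/v$ for such a point. Then
$r_{j+1}-r_i=\mathbf{N}(\mathbf{z}_i)/\mathbf{N}(\mathbf{z}_0)$, which gives (i). If the
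approximation is close enough, we also have $r_{j+1}>r_j$, condition (ii), and
\begin{equation} \label{far}
v_p(r_{j+1})<\min_{i\leq j}v_p(r_i)
\end{equation}
for all $p\in W$.

It remains to check (iii). Let $p\notin T$, and suppose first that (\ref{far}) holds. Then all
the new differences $r_{j+1}-r_i$ have the same valuation, and it is smaller than the valuation
of every old difference. So a centre of $r_1,\ldots,r_j$ is still a centre. Now suppose that
(\ref{far}) fails. Then $p\notin W$, so $r_1,\ldots,r_j$ lie in $\Z_p$ and are pairwise
incongruent modulo $p$. Also $r_{j+1}\in\Z_p$, and it is congruent to at most one of them.
Hence there is an index $c\leq j$ such that all differences, except possibly
$\pm(r_{j+1}-r_c)$, are units. This index satisfies (\ref{centre}), and the induction is
complete.

Fix the numbers $r_1<\cdots<r_k$ so obtained. We claim that for {\em every} prime $p$ there is
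$\xi_p\in\Q_p$ such that $(r_1,\ldots,r_k;\xi_p)$ is good at $p$. For $p\in T$ this follows
from (ii). For $p\notin T$, let $c$ be as in (\ref{centre}), and put $\xi_p=-r_c+p^{ds}$, where
$ds$ exceeds the valuations of all the differences. Then
$$ v_p(\xi_p+r_c)=ds, \qquad v_p(\xi_p+r_i)=v_p(r_i-r_c) \quad (i\neq c). $$
All these valuations are multiples of $f_p$, by (i) and since $f_p\mid d$. As $p\nmid h\Delta$,
this gives (\ref{g2}). Condition (\ref{g1}) follows from (i), and (\ref{g3}) follows from
(\ref{centre}) and the choice of $s$.

\bigskip

We can now write down the linear polynomials. Let $T'$ consist of $T$ and the finitely many
primes $p$ for which some $r_i$ is not in $\Z_p$ or some difference $r_j-r_i$, $i<j$, is not
in $\Z_p^*$. Put $D=\prod_{p\in T'}p^{\,t}$, where $t\geq1$ is so large that for every $p\in T'$
we have $t>v_p(\xi_p+r_i)$ for all $i$, and $(r_1,\ldots,r_k;\xi)$ is good at $p$ for all
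$\xi\in\xi_p+D\Z_p$. By the Chinese remainder theorem there is $x\in\Q$ such that
$x\in\xi_p+D\Z_p$ for $p\in T'$ and $x\in\Z_p$ for $p\notin T'$. Adding a multiple of $D$, we
may assume that $x+r_1>0$. Define
$$ c_i=\prod_{p\in T'}p^{\,v_p(h(x+r_i))}, \qquad a_i=\frac{hD}{c_i}, \qquad
b_i=\frac{h(x+r_i)}{c_i}, $$
and $L_i(m)=a_im+b_i$, so that
\begin{equation} \label{forms}
c_iL_i(m)=h(Dm+x+r_i).
\end{equation}

For $p\in T'$ we have $v_p(a_i)=t-v_p(\xi_p+r_i)>0$ and $v_p(b_i)=0$. For $p\notin T'$ we have
$v_p(a_i)=0$ and $v_p(b_i)\geq0$. Thus $a_i$ and $b_i$ are coprime positive integers, and the
prime factors of $a_i$ are exactly the primes in $T'$. The polynomials $L_i$ are distinct,
because they have distinct roots. No prime in $T'$ divides any value $L_i(m)$. If $p\notin T'$,
then $p>k$, while $L_1\cdots L_k$ has at most $k$ roots modulo $p$. So the system is admissible.

To see that $L_i$ is compatible, we apply Artin's reciprocity law in the abelian field
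$E_i=E\cap\Q(\zeta_{a_i})$ to the rational number $c_ib_i=h(x+r_i)$. This number is positive,
and by (\ref{g2}) it is a local norm from $E$, hence from $E_i$, at every $p\in T'$. So its local
symbols at the real place and at the primes in $T'$ are trivial. A prime $p\notin T'$ is
unramified in $E_i$, and the local symbol there is ${\rm Frob}_p^{v_p(b_i)}$. The product of these
remaining symbols is the restriction of $\zeta_{a_i}\mapsto\zeta_{a_i}^{b_i}$ to $E_i$, and by the
reciprocity law it is trivial. Therefore (\ref{sieve}) holds for $L_1,\ldots,L_k$.

For $i\neq j$ put $w_{ij}=c_i/|r_j-r_i|$. Its valuation is $0$ at every $p\notin T'$, and by
(\ref{g1})--(\ref{g3}) it is a non-negative multiple of $f_p$ at every $p\in T'$. Hence $w_{ij}$
is a positive integer which belongs to $\cN$. From (\ref{forms}) we obtain the identities
\begin{equation} \label{ident}
w_{ji}L_j(m)-w_{ij}L_i(m)=h \qquad (1\leq i<j\leq k).
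\end{equation}

Choose a constant $\lambda>0$ so small that for $y=\lfloor\lambda X\rfloor$ and large $X$ all the
numbers $w_{ij}L_i(2y)$ are at most $X$. By (\ref{sieve}), there is a pair $i<j$ such that
$L_i(m),L_j(m)\in\cP$ for $\gg X/(\log X)^k$ integers $m\in[y,2y)$. For each of them put
$n=w_{ij}L_i(m)$. These numbers $n$ are distinct and at most $X$. Since $\cN$ contains $\cP$ and
is closed under multiplication, (\ref{ident}) shows that $n\in\cN$ and $n+h\in\cN$. This
completes the proof of Theorem \ref{tm2}, and with it the proof of Theorem \ref{tm1}.

\bigskip

In view of Nowak's upper bound, our lower bound is best possible apart from the exponent of
$\log X$. We do not obtain the expected exponent, which for ideal norms from $E$ is $2-2/d$.
On the other hand, the pairs which we find have a very special form: both $n$ and $n+h$ are
bounded multiples of primes that split completely in $E$. Since $E$ can be chosen to contain the
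narrow Hilbert class fields of any finite list of number fields, Theorem \ref{tm1} also holds for
all fields in such a list simultaneously.

\begin{remark}
{\rm One expects that every $h$ for which there is no local obstruction is infinitely often a
difference of two norms. Theorem \ref{tm2} restricts $h$ at finitely many primes only, but
at those primes (\ref{loc}) is stronger than local solubility, and some such restriction is
inherent in the method. Suppose that $f_p>1$ and $v_p(h)=1$. In a good tuple, the numbers
$h(\xi+r_i)/(r_j-r_i)$ and $h(\xi+r_j)/(r_j-r_i)$, where $i<j$, lie in $N_p\cap\Z_p$ and differ by $h$,
so both are units. Hence all the $\xi+r_i$ have the same valuation $\nu$, and all the differences
$r_j-r_i$ have valuation $\nu+1$. This forces $k\leq p$. For a small prime $p$, such shifts are
therefore not covered, except with a bounded denominator as in Corollary \ref{cor1}.}
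\end{remark}

\end{document}
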